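\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\Hc}{\mathcal H}\newcommand{\Nc}{\mathcal N}\newcommand{\Rc}{\mathcal R}\newcommand{\Dc}{\mathcal D}\newcommand{\Gc}{\mathcal G}
\newcommand{\jp}[1]{\langle #1\rangle}\newcommand{\vs}{\varsigma}\newcommand{\Win}{W_{\mathrm{in}}}
\begin{document}
\title[Derivation of the phonon Boltzmann equation]{Derivation of the phonon Boltzmann equation for a weakly anharmonic crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Peierls' three-phonon Boltzmann equation from Newton's equations for an infinite crystal with a weak cubic anharmonicity. The dynamics contains no noise or dissipation, and the initial state may be far from equilibrium.

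More precisely, we consider a pinned crystal on $\Z^d$, $d\geq3$, with cubic bond interactions of strength $\lambda$ and homogeneous Gaussian data. We assume three nondegeneracy conditions on the dispersion relation, and verify them for explicit finite range crystals in dimension three. As $\lambda\to0$, the state at time $t/\lambda^2$ converges to the Gaussian state whose spectrum solves the phonon Boltzmann equation. This holds on the whole lifespan of that solution.
\end{abstract}
\maketitle

\section{Introduction}
In an insulating crystal, heat is carried by lattice vibrations. If the forces are harmonic, the normal modes do not interact. In 1929 Peierls \cite{Peierls} argued that a small anharmonicity makes them behave like a gas of particles, the phonons, which split and merge according to a kinetic equation. His equation remains the basis of the theory of thermal conduction in solids, and it is the oldest of the wave kinetic equations.

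The mathematical problem is to deduce it from the equations of motion. Spohn \cite{Spohn} gave this problem a precise form: take an infinite crystal with cubic anharmonicity of size $\lambda$, start it from a Gaussian state, and let $\lambda\to0$ at times of order $\lambda^{-2}$. Here we solve it for pinned crystals with anharmonic bonds and spatially homogeneous states. The guiding idea comes from Deng and Hani's derivation of the wave kinetic equation for the cubic Schr\"odinger equation \cite{DH}.

\subsection{Statement of the main result}
\subsubsection{The crystal as the microscopic system}
Let $\T=(\R/2\pi\Z)^d$, with Lebesgue measure of total mass one, and let $|k|$ be the distance from $k$ to $0$. Functions on $\T$ act on sequences as Fourier multipliers. Fix an even, strictly positive, real analytic dispersion relation $\omega$ and a finite set of bonds $\mathcal E\subset\Z^d$, for example the coordinate vectors. With $\nabla_eq_x=q_{x+e}-q_x$, the Hamiltonian is
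\begin{equation}\label{ham}\tag{HAM}
H=\sum_{x\in\Z^d}\Big(\tfrac12p_x^2+\tfrac12(\omega q)_x^2+\lambda^{-2}\sum_{e\in\mathcal E}U(\lambda\nabla_eq_x)\Big).
\end{equation}
We take $U(r)=r^3/3$ near $r=0$. The interaction is therefore $\frac\lambda3(\nabla_eq_x)^3$ unless a bond is stretched by an amount of order $\lambda^{-1}$.

A pure cubic has to be modified at such amplitudes to make the infinite system stable. We allow any $U\in C^3$ with $U''$ and $U'''$ bounded and $U(r)\geq-\omega_{\min}^2r^2/(32|\mathcal E|)$. The equations of motion are then globally Lipschitz on sequences of polynomial growth.

Put $a=(\omega q+ip)/\sqrt{2\omega}$. For a continuous function $W\geq0$ on $\T$, let $\mathbb P_W$ be the centered Gaussian law of $(q,p)$ with
\[\E\,a_x\overline{a_y}=\int W(k)e^{ik\cdot(x-y)}dk,\qquad \E\,a_xa_y=0.\]

\subsubsection{The phonon Boltzmann equation}
Let $V(k_0,k_1,k_2)=\sum_{e\in\mathcal E}\prod_{j=0}^2(e^{ik_j\cdot e}-1)$, and write $W_j=W(k_j)$, $\omega_j=\omega(k_j)$. Peierls' equation is
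\begin{equation}\label{pbe}\tag{PBE}
\begin{split}
\partial_tW(k)={}&\frac\pi2\int_{k_2=k-k_1}\frac{|V(-k,k_1,k_2)|^2}{\omega\omega_1\omega_2}\,\delta(\omega-\omega_1-\omega_2)(W_1W_2-WW_1-WW_2)\,dk_1\\
&+\pi\int_{k_2=k+k_1}\frac{|V(k,k_1,-k_2)|^2}{\omega\omega_1\omega_2}\,\delta(\omega+\omega_1-\omega_2)(W_1W_2+WW_2-WW_1)\,dk_1.
\end{split}
\end{equation}

\subsubsection{The main result}
We assume that the following hold for some $0<\eta\leq1/4$ and all choices of signs.
\begin{enumerate}
\item[(H1)] \emph{Dispersion.} $\sup_{x\in\Z^d}\big|\int e^{i(k\cdot x+t\omega(k))}dk\big|\lesssim\jp t^{-1-\eta}$.
\item[(H2)] \emph{Regular resonances.} For $\Omega=\omega(k)\pm\omega(k_1)\pm\omega(k-k_1)$,
\[\sup_k\int_{|\Omega|\leq3\eta}|\nabla_{k_1}\Omega|^{-2-\eta}\,dk_1<\infty.\]
\item[(H3)] \emph{No nesting.} Uniformly in $k$, $\nu$ and $s>0$,
\[|k|^2\,\big|\{k_1:|\omega(k_1)\pm\omega(k-k_1)-\nu|\leq s\}\big|\lesssim s^\eta.\]
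\end{enumerate}
By Lemma \ref{density} below, (H2) makes the right side of \eqref{pbe} a bounded quadratic map on $C(\T)$. Each continuous datum thus has a unique maximal solution.

\begin{thm}\label{main}
Let $d\geq3$ and assume \textup{(H1)--(H3)}. Let $0\leq\Win\in C^1(\T)$, and let $W$ be the solution of \eqref{pbe} with $W(0)=\Win$, defined on its maximal interval $[0,\tau_*)$. Start \eqref{ham} from the law $\mathbb P_{\Win}$, and fix any $\tau<\tau_*$.

Then for each $t\in[0,\tau]$ the law of $(q,p)(t/\lambda^2)$ converges to $\mathbb P_{W(t)}$ as $\lambda\to0$, in the sense of finite dimensional distributions. Moreover, for each $x\in\Z^d$,
\begin{equation}\label{limit}
\lim_{\lambda\to0}\ \sup_{0\leq t\leq\tau}\Big|\E\,(a_x\overline{a_0})(t/\lambda^2)-\int W(t,k)e^{ik\cdot x}dk\Big|=0.
\end{equation}
\end{thm}

In Proposition \ref{example} we check the hypotheses in dimension three for
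\begin{equation}\label{ex}
\omega=\omega_0+S+\epsilon S^2,\qquad S=2\sum_{j=1}^3(1-\cos k^j),\qquad 2<\omega_0<3,\quad0<\epsilon\ll1.
\end{equation}
This is a perturbation of an example in \cite{Spohn}. Its harmonic forces have finite range, and it admits three-phonon collisions.

\subsection{Comments on Theorem \ref{main}}
\subsubsection{Background work}
For crystals, the kinetic limit is known when the dynamics is linear. Lukkarinen and Spohn \cite{LS07} treated random masses, and Basile, Olla and Spohn \cite{BOS} treated a conservative noise. Both limit equations are linear. For the nonlinear Schr\"odinger equation on a lattice of dimension $d\geq4$, Lukkarinen and Spohn \cite{LS11} obtained the decay of \emph{equilibrium} time correlations at short kinetic times. Their error estimates rely on stationarity. See \cite{MNST} for recent work on fermions.

Out of equilibrium, Deng and Hani \cite{DH} reached the kinetic time for the cubic Schr\"odinger equation on a large torus. They later covered further scaling laws \cite{DH2} and the whole lifespan of the kinetic solution \cite{DH3}. These results concern four-wave collisions, and the size of the torus is tied to the coupling.

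For three-wave collisions, Ampatzoglou, Collot and Germain \cite{ACG} and Ma \cite{Ma} came within a small power of the kinetic time. Staffilani and Tran \cite{ST} reached it for a lattice equation of KdV type with a stochastic force that randomizes the phases. The results for the $\beta$-FPUT chain \cite{VW} concern times below the kinetic time. To our knowledge, the phonon Boltzmann equation has not previously been derived at the kinetic time for any Hamiltonian crystal.

\subsubsection{Criticality of the problem}
Gronwall's inequality controls \eqref{ham} up to times of order $\lambda^{-1}$. At time $\lambda^{-2}$ all Picard iterates have size one, even after the cancellations due to randomness. The order $n$ of the expansion must therefore grow as $\lambda\to0$, and the number of Feynman diagrams grows factorially in $n$.

\subsubsection{On the assumptions}
Condition (H1) plays the role of the dispersive hypothesis in \cite{LS11}. We use the bond form of the interaction through the bound $|V|\lesssim\min_j|k_j|$. The on-site cubic potential of \cite{Spohn} does not have this property and is not covered. We also do not treat acoustic bands, or potentials with a quartic term at $r=0$.

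\subsection{A high-level sketch of the proof}
The key idea of \cite{DH} is to beat the factorial with a rigidity theorem. Only exponentially many diagrams are of full size. Every other diagram gains a power of the small parameter proportional to the size of what is left when its regular parts and certain chains are removed. We follow this plan, including the reduction of a graph by local steps and the construction of the linearized inverse from diagrams. The same plan was recently used for a critical SPDE in \cite{DS}. Two changes let us reach infinite volume and long times.

First, we expand around the damped propagator of the kinetic solution. The loss terms then cancel, and the gain terms form a series with positive coefficients that converges as long as $W$ exists. Renormalized propagators go back to Wyld \cite{Wyld} and are central in \cite{ESY}. The positive series is a form of Wild's sum \cite{Wild}.

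Second, we estimate diagrams as compositions of operators between Bourgain spaces \cite{Bourgain}, in the spirit of the tensor norms of \cite{DNY}. A short algorithm then shows that all vertices outside a few ladders are paid for by gains. Causality makes long ladders superexponentially small.

Section \ref{setup} sets up the expansion and states the key estimate. Section \ref{regular} removes the regular parts of the diagrams, and Sections \ref{ops} and \ref{rigid} bound what remains. Section \ref{end} proves Theorem \ref{main}.

\section{Basic setup}\label{setup}
\subsection{Preliminary reductions}
Let $T=\lambda^{-2}$. From now on $t\in[0,\tau]$ denotes kinetic time, corresponding to physical time $Tt$. A \emph{mode} is a pair $\xi=(k,\vs)\in\T\times\{\pm1\}$. We put
\[-\xi=(-k,-\vs),\qquad \omega_\xi=\vs\omega(k),\qquad W(\xi)=W(\vs k).\]
The symbol $\int_k$ means integration in $k_1$, with $k_2=k-k_1$, and summation over $\vs_1,\vs_2$. Under this symbol,
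\[\Omega=\omega_\xi-\omega_{\xi_1}-\omega_{\xi_2},\qquad v=V(-k,k_1,k_2)\big(8\omega(k)\omega(k_1)\omega(k_2)\big)^{-1/2}.\]
For the pure cubic potential, the field $u=(a,\bar a)$ satisfies
\begin{equation}\label{ueq}
\partial_tu=-iT\omega_\xi u+\Nc(u,u),\qquad\widehat{\Nc(u,u')}(\xi)=-i\vs T^{1/2}\int_kv\,\hat u(\xi_1)\hat u'(\xi_2).
\end{equation}
In physical space $\Nc$ is built from pointwise products and convolutions with summable kernels, so it acts on stationary random fields. The modification of the cubic will enter only in Section \ref{end}.

Fix $\alpha=\eta/4$. The following lemma is proved in the appendix.

\begin{lem}\label{density}
For $f\in C(\T^2)$ and any signs, the image of $f(k,k_1)dk_1$ under $\Omega$ has a continuous density $\Dc_f(k,\nu)$ on $|\nu|\leq\eta$. We have $\|\Dc_f\|_{C^\gamma}\lesssim\|f\|_{C^\gamma}$ for $0\leq\gamma\leq\alpha$.
\end{lem}

Define
\[G(f,g)(\xi)=4\pi\int_k|v|^2\delta(\Omega)f(\xi_1)g(\xi_2),\qquad\Gamma[f](\xi)=4\vs\int_k\vs_2|v|^2\frac{i}{\Omega+i0}f(\xi_1).\]
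With $\Gamma=\Gamma[W]$, equation \eqref{pbe} reads $\partial_tW=G(W,W)-2(\operatorname{Re}\Gamma)W$.

By Lemma \ref{density}, both terms are bounded on $C(\T)$, and their $C^\alpha$ norms are $O(\|W\|_\infty\|W\|_{C^\alpha})$. Hence $W\in C^\infty([0,\tau];C^\alpha)$. The Cauchy integral of a jointly $C^\alpha$ density is $C^{\alpha/2}$ in the parameter, so $f\mapsto\Gamma[f]$ is bounded from $C^\alpha$ to $C^{\alpha/2}$. Also $\Gamma(-\xi)=\overline{\Gamma(\xi)}$.

\subsection{The ansatz}
The damped propagator is
\[R(\xi;t,s)=\mathbf 1_{s\leq t}\exp\Big(-\int_s^t\Gamma(\xi,t')dt'\Big).\]
From here on, subscripts on $W$ denote the terms of the following expansion. Put $W_0(t)=|R(t,0)|^2\Win$, and for $m\geq1$ put
\[W_m(t)=\int_0^t|R(t,s)|^2G_m(s)\,ds,\qquad G_m=\sum_{m_1+m_2=m-1}G(W_{m_1},W_{m_2}).\]

\begin{lem}\label{wild}
We have $\sum_mW_m=W$. There is $\rho>1$ such that $\sum_m\rho^{2m}\|W_m\|_{C^j_tC^\alpha_k}<\infty$ for every $j$.
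\end{lem}
\begin{proof}
Keep $\Gamma$ fixed, and consider $\partial_tY=yG(Y,Y)-2(\operatorname{Re}\Gamma)Y$ with $Y(0)=\Win$. This is an ODE in $C(\T)$, and for $y=1$ it has the solution $W$ on $[0,\tau]$. It therefore has a solution on $[0,\tau]$ for some $y>1$.

Since $G$ preserves positivity, $Y$ and all $W_m$ are nonnegative. Duhamel's formula and induction give $\sum_{m\leq M}y^mW_m\leq Y$. Thus $\|W_m\|_\infty\lesssim y^{-m}$. The sum $\sum W_m$ solves the ODE with $y=1$, so it equals $W$.

Take $1<\rho^2<y$, and let $S_M=\sum_{m\leq M}\rho^{2m}\|W_m\|_{C^\alpha}$. The bound $\|G(f,g)\|_{C^\alpha}\lesssim\|f\|_{C^\alpha}\|g\|_\infty+\|f\|_\infty\|g\|_{C^\alpha}$ gives $S_M(t)\lesssim1+\int_0^tS_M$, uniformly in $M$. Gronwall's inequality and the recursion prove the case $j=0$. For $j\geq1$, differentiate the recursion.
\end{proof}

Let $\Gamma_m=\Gamma[W_m]$ and $\Rc(t,s)=e^{-iT\omega_\xi(t-s)}R(t,s)$. Set $u^{(0)}(t)=\Rc(t,0)u(0)$, and for $n\geq1$ set
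\begin{equation}\label{iter}
u^{(n)}(t)=\int_0^t\Rc(t,t')\Big[\sum_{n_1+n_2=n-1}\Nc(u^{(n_1)},u^{(n_2)})+\sum_{2m+2\leq n}\Gamma_mu^{(n-2m-2)}\Big](t')\,dt'.
\end{equation}
We also need the linearized expansion. The matrices $\phi^{(n)}(t,s)$ are defined by $\phi^{(0)}(t,s)=\Rc(t,s)$ and the same recursion, with the bracket replaced by
\[2\sum\Nc(u^{(n_1)},\phi^{(n_2)})+\sum\Gamma_m\phi^{(n-2m-2)}.\]
All entries of these objects lie in finite Wiener chaoses. Our ansatz is
\[\tilde u=\sum_{n\leq N}u^{(n)},\qquad\tilde\phi=\sum_{n\leq N}\phi^{(n)},\qquad N=\lfloor(\log T)^2\rfloor.\]

\subsection{Notations and estimates}
\subsubsection{Parameters and norms}
Let $\kappa>0$ be sufficiently small, and set
\[\beta_0=\tfrac12-\tfrac\eta4,\qquad\beta=\tfrac12-\kappa,\qquad b=\tfrac12+\kappa.\]
The ansatz does not depend on $\kappa$. In exponents, $c>0$ depends only on $\eta$, and $C$ is absolute. Multiplicative constants may depend on everything except $T$ and the diagram under consideration.

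For $s\geq0$ we write $H^s=H^s([0,\tau])$, and $H^{-s}$ is its dual. When $s<1/2$, extension by zero maps $H^s$ boundedly into $H^s(\R)$, and we use this extension to take Fourier transforms. Let $\Hc^s=L^2(\T\times\{\pm1\};H^s)$. Tensor products are Hilbert tensor products. For a kernel $K(\xi;t,s)$, a norm such as $\|K\|_{H^{-\beta}\to H^\beta}$ includes a supremum over the mode.

Let $\mu_\xi$ be the image under $T\Omega$ of the measure $T|v|^2$ in $\int_k$. It is supported in $|x|\lesssim T$ and has mass $O(T|k|^2)$. By Lemma \ref{density}, a unit interval in $[-\eta T,\eta T]$ has mass $O(|k|^2)$. By (H3), every unit interval has mass $O(T^{1-\eta})$. Consequently, if $0\leq h(x)\lesssim w^{-1}\jp{x/w}^{-1-\kappa}$ with $1\lesssim w\lesssim T$, then
\begin{equation}\label{D}
(h*\mu_\xi)(\sigma)\lesssim|k|^2+T^{1-\eta}\mathbf 1_{|\sigma|\geq\eta T/2}\lesssim\jp\sigma^{1-\eta}.
\end{equation}

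\subsubsection{The key estimate}
An \emph{observable} is a sequence $X^{(n)}$ given by one fixed entry of $\mathsf mu^{(n)}(t)$ or of $\mathsf m\phi^{(n)}(t,s)$, where $\mathsf m$ is a continuous multiplier bounded by one. The complex conjugate of an observable is an observable.

\begin{prop}\label{key}
For every $j\geq1$ and $\varepsilon>0$, uniformly over observables $X_1,\dots,X_j$,
\begin{equation}\label{keyest}
\sum_{n_1,\dots,n_j\leq N}\rho^{n_1+\dots+n_j}\Big|\E\prod_{i=1}^jX_i^{(n_i)}\Big|\lesssim T^\varepsilon.
\end{equation}
Moreover, each moment of $\tilde u(t)$ differs from the corresponding moment of $\mathbb P_{W(t)}$ by $O(T^{-c})$, uniformly in $t\in[0,\tau]$.
\end{prop}

\section{Regular diagrams: cancellation of bubbles}\label{regular}
\subsection{Trees and diagrams}
Give each observable a formal variable $z_i$, and let $X_i(z_i)=\sum_nz_i^nX_i^{(n)}$. Put
\[\Gamma(z)=\sum_mz^{2m+2}\Gamma_m,\qquad P(z)=(1-R\Gamma(z))^{-1}R.\]
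Iterating \eqref{iter} writes $X_i(z_i)$ as a sum over plane binary trees. By Wick's theorem, $\E\prod X_i(z_i)$ is a sum over \emph{diagrams}. A diagram consists of $j$ such trees, one distinguished \emph{source} leaf in each tree that comes from $\phi$, and a pairing of the other leaves.

We view a diagram as a graph whose vertices are the branching nodes, all of degree three. A \emph{response edge} joins a node or a source to its parent, or to the observation point. A pair of leaves forms a \emph{correlation edge}. The observation points and sources are the \emph{external ends}. Moving the factors $e^{-iT\omega_\xi t}$ to the vertices gives the following rules.
\begin{itemize}
\item The two ends of an edge carry opposite modes, and the three momenta at a vertex sum to zero.
\item A vertex of the $i$-th tree has a time $t\in[0,\tau]$ and the factor $\pm iz_iT^{1/2}v\,e^{iT\Omega t}$.
\item A response edge carries $P(z_i)$. A correlation edge between trees $i$ and $i'$ carries $P(z_i)IP(z_{i'})^\dagger$. Here $I=\Win\,\delta_0\otimes\delta_0$ and $K^\dagger(\xi;t,s)=K(-\xi;s,t)$.
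\item An external end has a fixed time and carries a function of the mode bounded by one.
\end{itemize}
All multipliers are continuous, so these rules are justified by approximating them with trigonometric polynomials. If an edge cuts off a part with no external end, its momentum is zero. Since $v$ then vanishes, we discard such diagrams.

\subsection{Main kernels}
Let $C_0=RIR^\dagger$, and let $C_m=RG_mR^\dagger$ for $m\geq1$. We call $R$ and the $C_m$ the \emph{main kernels}. With $Q(t)=R(t,0)$ they have the form
\[R=\mathbf 1_{s\leq t}\,\frac{Q(t)}{Q(s)},\qquad C_m=Q(t)\overline{Q(s)}\,\frac{W_m}{|Q|^2}(\min(t,s)).\]
Extend these functions of one variable smoothly and insert cutoffs. On $[0,\tau]^2$ we obtain
\begin{equation}\label{rep}
K(\xi;t,s)=\iint\hat K(\xi;\sigma,\zeta)e^{i\sigma(t-s)+i\zeta s}d\sigma\,d\zeta,\qquad|\hat K|\lesssim\jp\sigma^{-1}\jp\zeta^{-10}.
\end{equation}
The kernels $C_m$ and $R-R_*$, where $R_*=\mathbf 1_{s\leq t}e^{-(t-s)}$, have no jump on the diagonal. For them
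\begin{equation}\label{rep2}
|\hat K|\lesssim\jp\sigma^{-2}\jp\zeta^{-10}.
\end{equation}
By \eqref{rep}, main kernels map $H^{-s}$ to $H^{1-s}$ for $0\leq s\leq1$.

In all estimates, the constants attached to $C_m$ are summable against $\rho^{2m}$, by Lemma \ref{wild}. The norm of a formal power series will always mean the sum of the norms of its coefficients, weighted by $\rho^{\mathrm{degree}}$.

\subsection{Asymptotics of a bubble}
A \emph{bubble} is a pair of vertices joined by two edges. These are either a response edge and a correlation edge, or two correlation edges. Put main kernels on both edges, and sum over the four, respectively two, planar arrangements. This gives the kernels
\begin{align*}
\Sigma_m(\xi;t,s)&=-4\vs T\int_k\vs_2|v|^2e^{iT\Omega(t-s)}C_m(\xi_1;t,s)R(\xi_2;t,s),\\
\Pi_m(\xi;t,s)&=2T\sum_{m_1+m_2=m-1}\int_k|v|^2e^{iT\Omega(t-s)}C_{m_1}(\xi_1;t,s)C_{m_2}(\xi_2;t,s).
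\end{align*}
Below, $\Gamma_m$ and $G_m$ act by multiplication.

\begin{lem}\label{bubble}
In the norm of operators $H^{\beta_0}\to H^{-\beta_0}$,
\[\sum_{m\geq0}\rho^{2m}\|\Sigma_m+\Gamma_m\|+\sum_{m\geq1}\rho^{2m}\|\Pi_m-G_m\|\lesssim T^{-c}.\]
\end{lem}
\begin{proof}
We treat the part $s\leq t$; the other part of $\Pi_m$ is symmetric. The kernel is $T\int_k|v|^2Fe^{iT\Omega(t-s)}$, where $F$ is smooth in $(t,s)$ with values in $C^{\alpha/2}$. Extend $e^{t-s}F$ to a compactly supported function, and expand it in the exponentials $e^{i(\zeta t+\zeta's)}$. Multiplication by $e^{i\zeta t}$ has norm $O(\jp\zeta^{\beta_0})$ on $H^{\beta_0}$. We may therefore assume $F=e^{-(t-s)}f$, with $f$ independent of time and $\|f\|_{C^{\alpha/2}}\leq1$.

The operator is now a convolution with symbol $h((\sigma-i)/T)$, where
\[h(\nu)=\int_k\frac{i|v|^2f}{\Omega-\nu}.\]
By Lemma \ref{density} and the Plemelj--Privalov theorem, the symbol differs from $h(-i0)$ by $O((\jp\sigma/T)^{\alpha/2})$ when $|\sigma|\leq\eta T/2$. For larger $\sigma$ it is bounded by
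\[\int\jp{\sigma-x}^{-1}d\mu_\xi(x)\lesssim T^{1-\eta}\log T.\]
In both cases the difference is $O(T^{-c}\jp\sigma^{2\beta_0})$. Summing the expansion, the limit operator is multiplication by $\int_ki|v|^2F(t,t)/(\Omega+i0)$. Since $R(t,t)=1$ and $C_m(t,t)=W_m(t)$, the lemma follows.
\end{proof}

\subsection{Reduced diagrams}
Define $\Sigma(z)=\sum z^{2m+2}\Sigma_m$ and $\Pi=\sum(zz')^m\Pi_m$. Let $E(z)=\Sigma(z)+\Gamma(z)$, and put
\[\mathbf R(z)=(1-RE(z))^{-1}R,\qquad\mathbf C=\mathbf R(z)(I+\Pi)\mathbf R(z')^\dagger,\qquad C_*=\sum_m(zz')^mC_m.\]
We call $\mathbf R-R$ and $\mathbf C-C_*$ the \emph{small kernels}. Expanding them, each term is a product of main kernels separated by errors from Lemma \ref{bubble}, and contains at least one error. Summing a geometric series gives
\begin{equation}\label{small}
\|\mathbf R-R\|_{H^{-b}\to H^b}+\|\mathbf C-C_*\|_{H^{-b}\to H^b}\lesssim T^{-c}.
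\end{equation}

A \emph{reduced diagram} is a diagram in which each edge is labelled main or small, and no bubble has two main edges. Its main edges carry $R$ or $C_*$, and its small edges carry the small kernels.

\begin{prop}\label{cancel}
The formal series $\E\prod_iX_i(z_i)$ is the sum of the amplitudes of all reduced diagrams.
\end{prop}
\begin{proof}
The definitions give $P=(1+\mathbf R\Sigma)^{-1}\mathbf R$ and $\mathbf RI\mathbf R^\dagger=\mathbf C-\mathbf R\Pi\mathbf R^\dagger$. Substitute these identities on every edge. A response edge becomes a chain of edges $\mathbf R$ with any number of insertions $-\Sigma$. A correlation edge becomes two such chains, which meet at an edge $\mathbf C$ or at an insertion $-\Pi$.

Write each insertion as minus a bubble with two main edges, and split every $\mathbf R$ and $\mathbf C$ into its main and small parts. We obtain each labelled diagram once for every set $\mathcal S$ of its bubbles with two main edges, with sign $(-1)^{|\mathcal S|}$. Indeed, distinct bubbles have no common vertex, and contracting those in $\mathcal S$ recovers the original diagram. The sum over $\mathcal S$ vanishes unless there are no such bubbles.
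\end{proof}

\section{Non-regular diagrams I: operator bounds}\label{ops}
A \emph{network} is a connected part of a diagram, with its edges to the outside replaced by half-edges called \emph{legs}. Legs carry no kernel. If the legs are divided into inputs and outputs, the network is an operator from $\bigotimes\Hc^\beta$ to $\bigotimes\Hc^{-\beta}$. This is the norm we use unless stated otherwise. Every edge maps $\Hc^{-\beta}$ to $\Hc^\beta$, so these operators can be composed along edges.

A \emph{link} is any kernel that is diagonal in $k$, possibly mixes the two signs, and satisfies $\|K\|_{H^{-\beta}\to H^\beta}\leq1$.

\subsection{Vertices and rungs}
\begin{lem}\label{vertex}
A vertex with two inputs and one output has norm $O(T^{C\kappa})$, and so does its transpose. The norm is $O(T^{-c})$ in each of the following cases:
\begin{enumerate}
\item the output momentum is restricted to $|k|^2\lesssim T^{-\eta/4}$;
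\item one input momentum is restricted to a set of measure $O(T^{-3/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
Take Fourier transforms in time and apply Cauchy--Schwarz. Since $\jp\cdot^{-2\beta}*\jp\cdot^{-2\beta}\lesssim\jp\cdot^{4\kappa-1}$, the squared norm is at most a constant times
\[\sup_{\xi,\sigma}\jp\sigma^{-2\beta}\int\jp{\sigma-x}^{4\kappa-1}d\mu_\xi(x).\]
On the support of $\mu_\xi$ we have $\jp{\sigma-x}^{4\kappa-1}\lesssim(T\jp\sigma)^{5\kappa}\jp{\sigma-x}^{-1-\kappa}$. The general bound and case (1) now follow from \eqref{D}. In case (2) the restricted measure has total mass $O(T^{-1/2})$.
\end{proof}

A \emph{rung} consists of two vertices joined by an edge, each with one input and one output. It preserves the total momentum $k$ of the inputs. Let
\[\Lambda(k)=\max_\pm\sup_\nu\int\jp{T(\omega(k_1)\pm\omega(k-k_1)-\nu)}^{-1/4}dk_1\leq1.\]

\begin{lem}\label{rung}
For every fixed total momentum $k$, a rung with a main edge has norm $O(\Lambda(k)^{\eta/2})$, even with $\beta$ replaced by $\beta_0$. If the edge instead carries $g(T(t-s))$, the norm is at most a constant times
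\begin{equation}\label{gbound}
\int|g(y)|\min\big(\jp y^{-1-\eta},\Lambda(k)\big)\,dy.
\end{equation}
\end{lem}
\begin{proof}
We first prove \eqref{gbound}, for functions on all of $\R^2$. Fix the signs. Since $V$ is a trigonometric polynomial, the two factors $v$ form a finite sum of products of bounded functions of $k_1$ and of $k_1'$, times $1/\omega(k_1-k_1')$. With $y=T(t-s)$, the form to be estimated is
\[\int g(y)\iiint\frac{e^{\pm iy\omega(k_1-k_1')}}{\omega(k_1-k_1')}\,e^{iTs(J(k_1)+J'(k_1'))}\psi_y(k_1,s)\,\varphi_y(k_1',s)\,dk_1\,dk_1'\,ds\,dy.\]
Here $J$ and $J'$ have the form $\pm\omega(k_1)\pm\omega(k-k_1)$. The function $\psi_y(k_1,s)$ is $\psi(k_1;s+y/T,s)$ times a phase independent of $s$, and likewise for $\varphi_y$.

The trace of $H^{\beta_0}\otimes H^{\beta_0}$ on a line parallel to the diagonal lies in $H^{2\beta_0-1/2}\subset H^{1/4}$. So $\psi_y$ and $\varphi_y$ are bounded in $L^2_{k_1}H^{1/4}_s$, uniformly in $y$.

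By (H1), convolution with $e^{\pm iy\omega}/\omega$ has norm $O(\jp y^{-1-\eta})$ on $L^2(\T)$. This gives the first term in the minimum. Integrating first in $s$ gives instead the kernel $\jp{T(J+J')}^{-1/4}$, whose norm is at most $\Lambda(k)$ by Schur's test. This proves \eqref{gbound}. The same proof works with $v$ replaced by $1$.

The bound \eqref{gbound} covers $R_*$. It remains to treat kernels satisfying \eqref{rep2}. For fixed $\sigma$ and $\zeta$, absorb the exponential in \eqref{rep} into $\psi$. This costs $\jp\sigma^{2\beta_0}\jp\zeta$, which is integrable against \eqref{rep2}. The edge now carries a bounded function of the mode alone. In time Fourier variables, the form is dominated by the one with $g=v=1$, applied to $|\hat\psi|$ and $|\hat\varphi|$. So \eqref{gbound} applies again.
\end{proof}

Let $\mathfrak B=\{k:\Lambda(k)>T^{-\eta/32}\}$. We claim that
\begin{equation}\label{bad}
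|\mathfrak B|\lesssim T^{-3/2},\qquad|k|^2\lesssim T^{-\eta/4}\quad\text{for }k\in\mathfrak B.
\end{equation}
The second bound holds because (H3) gives $\Lambda(k)\lesssim T^{-1/8}+|k|^{-2}T^{-\eta/2}$. For the first, Jensen's inequality and the Fourier transform of $\jp\cdot^{-2}$ give
\[T\Lambda(k)^8\lesssim\sum_\pm\int\Big|\int e^{iy(\omega(k_1)\pm\omega(k-k_1))}dk_1\Big|\,dy.\]
By (H1) the right side is bounded in $L^2(dk)$, and Chebyshev's inequality finishes the proof.

\subsection{Configurations with a gain}
\begin{lem}\label{gain}
Each of the following networks has norm $O(T^{-c})$. Edges that are not required to be main may be arbitrary links.
\begin{enumerate}
\item A path $xyz$ with an input at each vertex and an output at each end, where $xy$ is main.
\item A triangle with inputs at $x,y$ and output at $o$, where $xy$ is main.
\item The same triangle, where $ox$ and $oy$ are main.
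\end{enumerate}
\end{lem}
\begin{proof}
In (1) and (2), apply the rung $xy$ first. If its total momentum is not in $\mathfrak B$, Lemma \ref{rung} gives the gain. Suppose it is in $\mathfrak B$. In (1), fix the momentum leaving $x$. The momentum passing from $y$ to $z$ then lies in a translate of $\mathfrak B$, and Lemma \ref{vertex}(2) applies at $z$. In (2), Lemma \ref{vertex}(1) applies at $o$.

For (3), fix the output mode and all signs. Test the output against $f\in H^\beta$ and the inputs against $\varphi\in L^2_{k_1'}(H^\beta\otimes H^\beta)$, both of norm one. The vertex $o$ and its two edges produce a function $\psi(k_1;t,s)$ of the times at $x$ and $y$. By \eqref{rep}, it has a Fourier representation $\hat\psi(k_1;\sigma_1,\sigma_2)$ with
\[A(k_1):=\|\hat\psi(k_1)\|_{L^1}\lesssim T^{1/2}|v|F(T\Omega_o),\qquad F=\jp\cdot^{\kappa-1}*|\hat f(-\cdot)|.\]
Schur's test with the weight $\jp\cdot^{-1/2}$ gives $\int\jp\sigma^{2\beta_0}F^2\,d\sigma\lesssim1$. Moreover $F$ varies by a bounded factor on unit intervals.

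Split $A=A'+A''$ according as $|T\Omega_o|>T^{1/2}$ or not. Since $2\beta_0=1-\eta/2$, the bound \eqref{D} gives $\|A'\|_2\lesssim T^{-\eta/8}$ and $\|A''\|_2\lesssim1$. The support of $A''$ has measure $O(T^{-1/2})$ by Lemma \ref{density}, so $\|A''\|_1\lesssim T^{-1/4}$.

Testing the link $xy$ against exponentials shows that its Fourier transform in the two times is $O(\jp\sigma^{-\beta}\jp{\sigma'}^{-\beta})$. By Cauchy--Schwarz in the frequencies of $\varphi$, the whole form is at most a constant times
\[T\int|\hat\psi(k_1;\sigma_1,\sigma_2)|\big(\jp{T\Omega_x+\sigma_1}^{4\kappa-1}+\jp{T\Omega_y+\sigma_2}^{4\kappa-1}\big)\|\varphi(k_1')\|\,d\sigma_1d\sigma_2dk_1dk_1'.\]
Write $T\jp{T\nu}^{4\kappa-1}=\int g(w)e^{iw\nu}dw$. Here $g$ is a Bessel kernel, with $|g(w)|\lesssim|w/T|^{-4\kappa}$. Each of $\Omega_x,\Omega_y$ equals $\pm\omega(k_1-k_1')$ plus a function of $k_1$ plus a function of $k_1'$.

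For fixed $w$ we are thus pairing a unit vector of $L^2$ with the convolution of $e^{\pm iw\omega}$ and a function bounded by $A$. By (H1) the form is at most a constant times
\[T^{4\kappa}\int|w|^{-4\kappa}\Big(\jp w^{-1-\eta}\|A'\|_2+\min\big(\jp w^{-1-\eta},\|A''\|_1\big)\Big)dw\lesssim T^{-c}.\qedhere\]
\end{proof}

\subsection{Ladders}
A \emph{ladder} of length $L$ has vertices $x_i,y_i$ for $1\leq i\leq L$, rungs $x_iy_i$, and \emph{rails} $x_ix_{i+1}$ and $y_iy_{i+1}$. Ladders correspond to the type II chains of \cite{DH}. They give no gain per rung, so we cannot afford to lose $T^{C\kappa}$ per rung.

\begin{lem}\label{ladder}
Consider a ladder of length $L$ in a diagram, with all rungs and rails main. Let $\theta>0$.
\begin{enumerate}
\item As an operator from one end to the other, the ladder has norm at most $C_\theta\theta^L$.
\item Join the two legs at one end by a kernel $K$ that is diagonal in $k$. The resulting network has one input and one output, and norm at most $C_\theta\theta^LT^{C\kappa}\|K\|_{H^{-b}\to H^b}$.
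\end{enumerate}
\end{lem}
\begin{proof}
We first prove both bounds with $C_1^L$ in place of $C_\theta\theta^L$. For (1) this follows from Lemma \ref{rung}. For (2) we may assume $L\geq2$, by Lemma \ref{vertex}.

\emph{Step 1: one rung in \textup{(2)}.} Each rung has total momentum zero. It maps the kernel $K$ inside it to a new kernel $\mathcal LK$. With $\mathcal S^q$ denoting the Schatten classes, let
\[\mathcal X_q=L^q_k\,\mathcal S^q(H^{-b}\to H^b),\qquad\mathcal Y_q=L^q_k\,\mathcal S^q(H^{\beta_0}\to H^{-\beta_0}).\]
For $q=\infty$ we use the operator norm.

Decompose $R_*=\sum_{0\leq i\lesssim\log T}g_i(T(t-s))$ by a smooth dyadic partition. Here $g_0$ is supported in $[0,2]$, and $g_i$ is supported where the argument is comparable to $2^i$. Let $\mathcal L_i$ be the corresponding maps. By \eqref{gbound},
\[\|\mathcal L_i\|_{\mathcal X_2\to\mathcal Y_2}\lesssim2^{-\eta i}.\]
For $i\geq1$ we have $g_i(Tt)=\int h(\sigma)e^{i\sigma t}d\sigma$, with $|h|\lesssim w^{-1}\jp{\sigma/w}^{-2}$ and $w=2^{-i}T$. Hence, for fixed outer momentum,
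\begin{equation}\label{rain}
|\langle(\mathcal L_iK)f,f'\rangle|\lesssim\iint T|v|^2|h(\sigma)|\,\|K(k_1)\|\,\|e^{i(T\Omega+\sigma)t}f\|_{H^{-b}}\|e^{i(T\Omega'-\sigma)s}f'\|_{H^{-b}}\,d\sigma\,dk_1.
\end{equation}
Apply Cauchy--Schwarz, and then \eqref{D} with the function $|h|*\jp\cdot^{-2b}$. The right side is at most a constant times
\[\|K\|_{\mathcal X_\infty}\|f\|_{H^{(1-\eta)/2}}\|f'\|_{H^{(1-\eta)/2}}.\]
The same bound holds for $i=0$. Indeed $b>1/2$, so $|\mathcal L_0K|\lesssim T\mathbf 1_{|t-s|\leq2/T}\int\|K(k_1)\|dk_1$. It also holds for a kernel satisfying \eqref{rep2}: take $w=1$ and absorb $e^{i\zeta s}$ into $f'$.

\emph{Step 2: interpolation.} Let $q=1/\kappa$. Complex interpolation gives $\|\mathcal L_i\|_{\mathcal X_q\to\mathcal Y_q}\lesssim2^{-2\eta i/q}$, which is summable. Kernels satisfying \eqref{rep2} are bounded at both endpoints. So every main rung is bounded from $\mathcal X_q$ to $\mathcal Y_q$, uniformly in $T$. A pair of rails is bounded from $\mathcal Y_q$ to $\mathcal X_q$.

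For the innermost rung, note that the embedding $H^{\beta_0}\subset H^{(1-\eta)/2}$ lies in $\mathcal S^q$. Step 1 therefore gives $\|\mathcal L\|_{\mathcal X_\infty\to\mathcal Y_q}\lesssim\log T$.

For the outermost rung, the function of $k_1$ multiplying $\|K(k_1)\|$ in \eqref{rain} is $O(1)$ in $L^1$ and $O(T)$ in $L^\infty$. H\"older's inequality gives $\|\mathcal L\|_{\mathcal X_q\to\mathcal Y_\infty}\lesssim T^\kappa\log T$. Composing these maps proves (2) with $C_1^L$.

\emph{Step 3: causality.} Start at a vertex of a middle rung and follow parents until leaving the ladder. This path consists of response edges and contains at least $L/2-1$ rails. Time increases along it.

On each of these rails, split $R$ smoothly into a short part with $t-s\leq2\delta$ and a long part with $t-s\geq\delta$. A term with more than $\tau/\delta$ long parts vanishes. Up to the factors $Q$, the short part is a convolution with symbol $O(\min(\delta,|\sigma|^{-1}))$. Its norm from $H^{-\beta_0}$ to $H^b$ is thus $O(\delta^{\eta/8})$, and the same holds for its transpose. The long part has norm $O(1)$.

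These are the only norms of the rails used above. We therefore gain a factor
\[C_2^L\,\delta^{\frac\eta8(L/2-1-\tau/\delta)},\]
with $C_2$ independent of $\delta$. Choose $\delta$ small in terms of $\theta$.
\end{proof}

\section{Non-regular diagrams II: a rigidity theorem}\label{rigid}
In this section a network has exactly one output and at least one input. A \emph{bridge} is an edge whose removal disconnects the network.

\begin{prop}[Rigidity]\label{rigidity}
Let $\mathcal M$ be a component of a reduced diagram, with its external edges replaced by legs. Suppose it has $n\geq1$ vertices and $\ell$ legs. There is an integer $r\geq0$ with the following properties.
\begin{enumerate}
\item The network has at most $r$ small edges. If $r=0$, it is a tree.
\item All but $C(r+\ell)$ vertices lie in at most $Cr$ disjoint ladders, where $C$ is absolute.
\item For every $\theta\in(0,1)$, we have $\|\mathcal M\|\leq\theta^n(C_\theta T^{C\kappa})^{r+\ell}\,T^{-cr}$.
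\end{enumerate}
\end{prop}

\subsection{The algorithm}
A \emph{block} is a network with at least one edge and no bridge. Each vertex of a block has at most one leg. Let $o$ be the vertex with the output, and call a vertex \emph{open} if it has an input. The open vertices form disjoint paths, which we call \emph{runs}. A run is \emph{free} if it is not adjacent to $o$. At most two runs are not free.

Suppose every bridge of a network has legs on both sides, as is true of $\mathcal M$. To \emph{split} the network, cut all its bridges. The pieces are blocks or single vertices. The output of each piece is the leg leading towards the old output. The network is the composition of its pieces and bridges, so its norm is at most the product of their norms.

A \emph{step} deletes one run from a block $B$, turns the two edges that attached it into inputs, and splits the result. The blocks obtained are the \emph{children} of $B$. Since $B$ has no bridge, the pieces lie along a path from one new input to the other. A piece that is a single vertex had a leg in $B$.

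We split $\mathcal M$ and then apply steps until no block remains. We always use the first applicable rule below.
\begin{enumerate}
\item[(a)] If some run has at least three vertices, delete it.
\item[(b)] If there is a free run, delete a shortest free run. In case of a tie, prefer a run formed by the two vertices opened in the preceding step.
\item[(c)] If there are at least two inputs, delete any run.
\item[(d)] Otherwise there is one open vertex, and it is adjacent to $o$. Delete it.
\end{enumerate}
Steps (a) and (c) are called \emph{good}. Let $r$ be the number of good steps plus the number of small edges.

\subsection{Proof of Proposition \ref{rigidity}}
\subsubsection{Most steps are quiet}
A childless block is a cycle with a leg at every vertex. If its length is at least three, its step is good. Otherwise it is a bubble and contains a small edge. Childless blocks are disjoint, so there are at most $r$ of them. This proves (1). It also shows that the steps with two or more children have at most $2r$ children in total.

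Call a step \emph{quiet} if it is not good, it has exactly one child, and that child has no run of three or more vertices. There are $O(r)$ other steps, and they have $O(r)$ children. The quiet steps therefore form $O(r)$ maximal sequences, in which each step acts on the child of the previous one.

In a quiet step (b), the two neighbors of the run have no legs in $B$. Both end pieces are then blocks, so they coincide. The child is thus $B$ minus the run, with the same output and at least two inputs.

In a quiet step (d), the child is $B$ minus the open vertex and $o$, and it again has one input. Each sequence therefore consists of steps (d) followed by steps (b). Its steps (d) remove the successive rungs of one ladder.

\subsubsection{Few quiet steps delete a single vertex}
Let $p(B)$ be the sum of $\min(\text{length},2)$ over the runs of $B$. A quiet step (b) that deletes one vertex increases $p$ by one. The other quiet steps preserve $p$.

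For any step with $m$ children we have
\[p(B)\leq\sum_{\text{children }B'}p(B')+C(1+m).\]
Indeed, the single-vertex pieces form at most $m+1$ stretches of the path of pieces, and these contain at most $m+2$ runs of $B$. A run lying in a child stays open. Each child has at most two new open vertices, and each of these joins at most two runs.

The sum of $p$ over the current blocks starts nonnegative and ends at zero. Hence only $O(r)$ quiet steps (b) delete a single vertex.

\subsubsection{The remaining quiet steps form ladders}
Consider two consecutive quiet steps that both delete free runs of length two. Let $x',y'$ be the vertices opened by the first step.

The run of $x'$ may fail to be free. This happens at most four times in a sequence, because steps (b) do not delete such runs, and these runs contain at most four vertices.

Otherwise the run of $x'$ is a free pair $\{x',w\}$, by rule (b). If $w$ had been open before the first step, it would have been a free run of length one, and rule (b) would not have chosen a pair. So $w=y'$, and the second step deletes $\{x',y'\}$. It follows that the quiet steps deleting pairs remove $O(r)$ ladders.

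Finally, discard from all ladders the rungs that touch a small edge. We are left with $O(r)$ ladders whose edges are main, and $O(r)$ other steps.

\subsubsection{Counting the other vertices}
The quantity ``number of legs minus two'' is additive under splitting, and equals one for a single vertex. Deleting a run of length $m$ changes it by $2-m$.

Let $n_0$ be the number of single vertices in the first splitting. Let $n_s$ be the number of vertices that step $s$ disposes of, counting both the run and the single-vertex pieces. Then
\[n_0+\sum_s(n_s-2)=\ell-2.\]
Ladder steps have $n_s=2$. So only $\ell+O(r)$ vertices lie outside the ladders, which proves (2).

\subsubsection{The norm}
A run is an operator from its inputs to its two attaching edges. Its first vertex maps one leg to two, and each later vertex maps two legs to one. By Lemma \ref{vertex}, every vertex outside the ladders thus costs $O(T^{C\kappa})$. By \eqref{small}, every small edge gains $T^{-c}$.

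A step (a) gains $T^{-c}$ by Lemma \ref{gain}(1), provided the first edge of its run is main.

In a step (c), all legs of $B$ lie on one path through $o$. The rest of $B$ is either one edge or a chain of children, each with two legs. It is a link times the product of the norms of the children and connecting edges. So $B$ is a cycle in which one edge has been replaced by this link.
\begin{itemize}
\item With three or four inputs, the cycle has three consecutive open vertices, two of which are joined by an actual edge. Lemma \ref{gain}(1) applies.
\item With two inputs forming one run, Lemma \ref{gain}(2) applies.
\item With two inputs on opposite sides of $o$, Lemma \ref{gain}(3) applies.
\end{itemize}
Each case gains $T^{-c}$, unless one of the edges required to be main is small. Different good steps use different edges, so the total number of gains is at least $r/2$.

We bound a ladder made of steps (b) by Lemma \ref{ladder}(1). For a ladder made of steps (d) we use Lemma \ref{ladder}(2), where $K$ is the inner block together with its two attaching edges. All edges map $H^{-b}\to H^\beta$ and $H^{-\beta}\to H^b$. So $\|K\|_{H^{-b}\to H^b}$ is at most a constant times the norm of the inner block. Multiplying all these bounds gives (3).\qed

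\subsection{Proof of Proposition \ref{key}}
By Proposition \ref{cancel}, the left side of \eqref{keyest} is at most the sum of the weighted norms of the amplitudes of reduced diagrams with $n\leq jN$ vertices. Each has $\ell\leq2j$ external ends.

An external end is a bounded function of the mode times a Dirac mass in time. It is therefore bounded in $\Hc^{-b}$, and its edge maps it into $\Hc^\beta$. Let $r$ be the sum of the integers from Proposition \ref{rigidity} over the components, plus the number of small external edges. The diagram contributes at most
\[(\rho\theta)^n(C_\theta T^{C\kappa})^{r+\ell}\,T^{-cr}.\]

The number of diagrams with given $n$ and $r$ is at most $C^n(n+\ell)^{C(r+\ell)}$, with $C$ absolute. To see this, choose the lengths of the ladders, the connections among the $O(r+\ell)$ remaining half-edges, and the small edges. Then mark the half-edges at each vertex as parent, left child and right child. These choices determine the diagram.

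Choose $\theta$ with $C\rho\theta\leq1/2$. Since $n+\ell\lesssim(\log T)^2$, the sum over all diagrams is $O(T^{C\kappa j})$. The sum over those with $r\geq1$ is $O(T^{C\kappa j-c})$. Taking $\kappa$ small in terms of $j$ and $\varepsilon$ proves \eqref{keyest}.

The diagrams with $r=0$ are forests with main edges, and there are finitely many of them. Suppose such a forest has a vertex. Then it has a vertex with two external edges, which we take as inputs.

For fixed modes, the product of these two kernels has bounded variation in the time of the vertex. The output of the vertex therefore has Fourier transform $O(T^{1/2}\int_k|v|\jp{\sigma-T\Omega}^{-1})$. By Cauchy--Schwarz, \eqref{D} and Lemma \ref{density}, its squared $H^{-\beta}$ norm is at most a constant times
\[T^\kappa\int_k\int\jp\sigma^{3\kappa-\eta}\jp{\sigma-T\Omega}^{-1}d\sigma\lesssim T^\kappa\int_k\jp{T\Omega}^{-\eta/2}\lesssim T^{\kappa-\eta/2}.\]
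So these forests contribute $O(T^{-c})$.

For a moment of $\tilde u(t)$, only the diagrams without vertices remain. They give Wick's formula with spectrum $\sum_{m\leq N}C_m(t,t)=W(t)+O(\rho^{-2N})$.\qed

\section{The endgame}\label{end}
Write $Z=(q,p)$. The equations of motion have the form $\partial_tZ=T(\mathsf LZ+f(Z))$. The linear operator $\mathsf L$ has an exponentially decaying kernel. The map $f$ has finite range, and its first two derivatives are bounded uniformly in $\lambda$.

Let $f_2$ be the force of the pure cubic potential. It agrees with $f$ wherever the nearby displacements are $o(T^{1/2})$. Let $\tilde Z$ and $\tilde\Gc$ denote $\tilde u$ and $\tilde\phi$ in the variables $(q,p)$. Both are real.

\begin{prop}\label{close}
For every $x$, we have $\sup_{t\leq\tau}|Z_x(t)-\tilde Z_x(t)|\to0$ in probability.
\end{prop}
\begin{proof}
\emph{Step 1: the residuals.} By \eqref{iter} and $\sum\Gamma_m=\Gamma$,
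\[\partial_t\tilde u+iT\omega_\xi\tilde u-\Nc(\tilde u,\tilde u)=-\sum_{\substack{n_1,n_2\leq N\\n_1+n_2\geq N}}\Nc(u^{(n_1)},u^{(n_2)})-\sum_{\substack{n\leq N\\n+2m+2>N}}\Gamma_mu^{(n)}.\]
The analogous identity holds for $\tilde\phi$. We write the two identities as
\[\partial_t\tilde Z=T(\mathsf L\tilde Z+f_2(\tilde Z))+\mathsf r,\qquad\partial_t\tilde\Gc=T(\mathsf L+f_2'(\tilde Z))\tilde\Gc+\mathsf R,\]
with $\tilde Z(0)=Z(0)$ and $\tilde\Gc(s,s)=\mathrm{Id}$.

By \eqref{keyest}, every observable satisfies $\|X^{(n)}\|_{L^j}\lesssim T^\varepsilon\rho^{-n}$ for $n\leq N$ and any fixed $j$. So the entries of $\tilde Z$ and $\tilde\Gc$ are $O(T^{1/8})$ in every $L^j$, and their $t$-derivatives are $O(T^2)$. Since $N=\lfloor(\log T)^2\rfloor$, the entries of $\mathsf r$ and $\mathsf R$ are smaller than any power of $T$ in every $L^j$.

Fix a large constant $A$. We use Markov's inequality and the bound $\sup_t|g|^j\lesssim\int(|g|^j+|g|^{j-1}|\partial_tg|)\,dt$. With probability tending to one, the following hold for all $x,y$:
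\begin{gather*}
\sup_t|\tilde Z_x|\leq T^{1/4}\quad\text{if }|x|\leq2T^4,\\
\sup_t|\tilde Z_x|+\sup_t\|\tilde\Gc(t,\cdot)_{xy}\|_{L^2}\leq T^3(\jp x\jp y)^{d+1},\\
\|\mathsf r_x\|_{L^2_t}+\|\mathsf R_{xy}\|_{L^2_{t,s}}\leq T^{-3A}(\jp x\jp y)^{d+1}.
\end{gather*}
We work on this event. Then $f$ and $f_2$, and their derivatives, agree at $\tilde Z$ on the ball of radius $3T^4/2$.

\emph{Step 2: the linearized flow.} Let $\Gc(t,s)$ be the propagator of $T(\mathsf L+f'(\tilde Z))$. Gronwall's inequality with exponential weights gives constants $C_3,\gamma>0$ such that
\begin{equation}\label{cone}
|\Gc(t,s)_{xy}|\leq e^{C_3T|t-s|-\gamma|x-y|}.
\end{equation}
Sites at distance more than $T^2$ from $x$ are therefore negligible in all the sums below. For $|x|\leq T^4$ let
\[M^2=\int_0^t\sum_{|y-x|\leq T^2}|\Gc(t,s)_{xy}|^2ds<\infty.\]
Duhamel's formula gives
\[\Gc(t,s)=\tilde\Gc(t,s)-\int_s^t\Gc(t,s')\big[\mathsf R+T(f_2'-f')(\tilde Z)\tilde\Gc\big](s',s)\,ds'.\]
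The second term in the bracket vanishes within distance $T^2$ of $x$. Hence $M\leq T^{C_4}+T^{C_4-3A}M$, where $C_4$ depends only on $d$. For $A$ large we get $M\leq2T^{C_4}$.

\emph{Step 3: bootstrap.} Let $D=Z-\tilde Z$. Gronwall's inequality with polynomial weights gives $|D_y|\leq e^{O(T)}\jp y^{2d+2}$ everywhere. We prove by induction on $i$ that
\[|D_x(t)|\leq T^{-A}\qquad\text{for }t\leq\min(i/T,\tau)\text{ and }|x|\leq T^4-3iT^2.\]
This is trivial for $i=0$. Assume it for $i$. Gronwall's inequality with exponential weights, over a time interval of length $1/T$, gives $|D|\lesssim T^{-A}$ up to time $(i+1)/T$ on the ball of radius $T^4-(3i+1)T^2$.

Now write
\[D(t)=\int_0^t\Gc(t,s)\big[T\big(f(Z)-f_2(\tilde Z)-f'(\tilde Z)D\big)-\mathsf r\big](s)\,ds.\]
Let $|x|\leq T^4-3(i+1)T^2$. Within distance $T^2$ of $x$, the first term in the bracket is $O(T^{1-2A})$. Step 2 and \eqref{cone} give $|D_x|\leq T^{C_5-2A}$, with $C_5$ depending only on $d$. Taking $A>C_5$ closes the induction. Only $O(T)$ steps are needed, so the final radius is at least $T^4/2$.
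\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda\to0$ and $t_\lambda\to t$ in $[0,\tau]$. By Proposition \ref{key} and the method of moments, $\tilde Z(t_\lambda)$ converges in law to $\mathbb P_{W(t)}$. By Proposition \ref{close}, so does $Z(t_\lambda)$.

To obtain \eqref{limit} we need uniform integrability. Put $m=\omega_{\min}$ and
\[h=\tfrac12p_0^2+\tfrac12\big((\omega^2-\tfrac{m^2}2)^{1/2}q\big)_0^2+\tfrac{m^2}8q_0^2+\sum_{e\in\mathcal E}\Big[\lambda^{-2}U(\lambda\nabla_eq_0)+\tfrac{m^2}{16|\mathcal E|}(q_0^2+q_e^2)\Big].\]
The brackets are nonnegative by our assumption on $U$, so $h\gtrsim p_0^2+q_0^2$. By translation invariance, $\E h$ is the mean energy per site and is conserved. Its initial value tends to $\int\omega\Win$. In particular the second moments of $Z$ stay bounded.

It follows that $h(t_\lambda)$ converges in law to its quadratic part under $\mathbb P_{W(t)}$. This limit has mean $\int\omega W(t)$, which equals $\int\omega\Win$ because \eqref{pbe} conserves energy. Nonnegative variables that converge in law together with their means are uniformly integrable. So the covariances of $Z(t_\lambda)$ converge. Finally, $a$ is obtained from $Z$ by convolution with summable kernels, and the sequence $t_\lambda$ was arbitrary. This proves \eqref{limit}.
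\end{proof}

\appendix
\section{Preliminary lemmas}
\subsection{Proof of Lemma \ref{density}}
Gradients are taken in $k_1$. Let $X=\nabla\Omega/|\nabla\Omega|^2$. If $g\in C^1$ is supported where $\nabla\Omega\neq0$, integration by parts gives
\[\Dc_g=-\int_{\Omega>\nu}\operatorname{div}(gX)\,dk_1,\qquad\partial_\nu\Dc_g=\Dc_{\operatorname{div}(gX)},\qquad\partial_k\Dc_g=\Dc_{\partial_kg-\operatorname{div}(g\,\partial_k\Omega\,X)}.\]
For dyadic $s\lesssim1$, let $\chi_s$ be a smooth cutoff to $\{|\Omega|\leq2\eta,\ |\nabla\Omega|\sim s\}$. Choose these so that $\sum\chi_s=1$ where $|\Omega|\leq\eta$ and $\nabla\Omega\neq0$. By (H2), the set where $|\Omega|\leq\eta$ and $\nabla\Omega=0$ is null.

Also by (H2), a slightly wider cutoff $\tilde\chi_s$ has support of measure $O(s^{2+\eta})$. Since $|\operatorname{div}(\tilde\chi_sX)|\lesssim s^{-2}$, the first identity gives $\Dc_{\tilde\chi_s}\lesssim s^\eta$. Hence $\|\Dc_{f\chi_s}\|_\infty\lesssim s^\eta\|f\|_\infty$. The other two identities give $\|\Dc_{f\chi_s}\|_{C^1}\lesssim s^{\eta-2}\|f\|_{C^1}$. By interpolation,
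\[\|\Dc_{f\chi_s}\|_{C^\gamma}\lesssim s^{\eta-2\gamma}\|f\|_{C^\gamma}.\]
This is summable in $s$ for $\gamma\leq\alpha$.\qed

\subsection{Three dimensional examples}
\begin{prop}\label{example}
Fix $2<\omega_0<3$. For small $\epsilon>0$, the dispersion relation \eqref{ex} satisfies \textup{(H1)--(H3)}, and $\omega(k_1+k_2)-\omega(k_1)-\omega(k_2)$ changes sign.
\end{prop}
\begin{proof}
\emph{Resonances and \textup{(H2)}.} First let $\epsilon=0$. The sum of three positive frequencies never vanishes. For the other signs, up to an overall sign,
\[\Omega=-\omega_0+\sum_{j=1}^3(4c_j\cos\vartheta_j-4c_j^2).\]
Here $c_j$ is $\cos(k^j/2)$ or $\sin(k^j/2)$, and $\vartheta_j$ is a translate of $k_1^j$. Each summand has maximum $1$, so $\Omega$ changes sign when $\omega_0<3$.

Since $\omega_0>2$, the equation $\Omega=0$ forces all $c_j\neq0$. Every critical point with $\Omega=0$ is therefore nondegenerate. By compactness, the Hessian is uniformly invertible where $|\Omega|+|\nabla\Omega|$ is small. This persists for small $\epsilon$, and implies (H2) for small $\eta$.

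\emph{Condition \textup{(H3)}.} The function $k_1\mapsto\omega(k_1)\pm\omega(k-k_1)$ is a trigonometric polynomial of degree two. The Fourier coefficients of $\omega$ at the coordinate vectors $e_j$ and at $2e_j$ are nonzero. So this polynomial has a nonconstant coefficient of size $\gtrsim|k|$.

By equivalence of norms in finite dimension, at every point some derivative of bounded positive order is $\gtrsim|k|$. The standard sublevel set estimate then gives measure $O(\min(1,(s/|k|)^\eta))$ for small $\eta$. This implies (H3).

\emph{Condition \textup{(H1)}.} We argue as is done for the lattice wave and Klein--Gordon equations in \cite{Schultz,CI}. Write $\omega=F(S)$. Its Hessian is
\[2F'(S)\operatorname{diag}(\cos k^j)+2\epsilon\,\nabla S\otimes\nabla S.\]
This matrix has rank at least two unless all three cosines vanish.

The level sets of $\nabla\omega$ are finite. Indeed, $\nabla\omega=w$ implies
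\[S=6-2\sum_j\pm\big(1-w_j^2/(4F'(S)^2)\big)^{1/2}.\]
This algebraic relation in $S$ is not an identity, because every branch of its right side is bounded as $S\to\infty$. So $S$, and hence each $\sin k^j$, takes finitely many values.

Near a point of rank at least two, stationary phase in two variables gives a factor $|t|^{-1}$. The remaining phase is analytic in one variable. It is nonconstant, since the critical point is isolated. Van der Corput's lemma gives a further power of $|t|^{-1}$, uniformly for nearby values of $x/t$.

At the other points write $k^j=\pm(\pi/2+y_j)$. The Hessian has rank one and kernel $\{\sum y_j=0\}$. On this plane the cubic part of the phase is a nonzero multiple of $y_1y_2y_3$, so the singularity has type $D_4$. By Duistermaat's uniform estimate for simple singularities \cite{Duistermaat}, a three dimensional oscillatory integral localized near such a point is $O(|t|^{-7/6})$, uniformly under small linear perturbations of the phase. A partition of unity gives (H1).
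\end{proof}

\end{document}
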